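\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,geometry,setspace}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{\bf Nonparametric Interactive Fixed Effects in Short Panels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\onehalfspacing
\maketitle

\begin{abstract}
Short-panel estimators of the interactive effects (IE) model rely on the individual effects entering linearly. We let a $d$-dimensional effect enter each period through an unknown nonlinear function. The effect may depend on the regressors in any way, the number of periods $T$ is fixed, and the errors have an unknown distribution with unrestricted serial dependence. Mean independence of the errors is then insufficient for every $T$. With errors that are independent of the regressors and the effect, we show that the slopes on continuous regressors are always identified if and only if $T>2d$, exactly as in the linear model. For bounded effects, a Gaussian error component with arbitrary conditional heteroskedasticity is also allowed. The threshold extends to outcomes that are nonseparable in the regressors and the effect: observationally equivalent models have the same marginal effects in all but at most $2d$ periods. This identifies distributions of heterogeneous causal effects from $2d+1$ periods, without serial independence, monotonicity, or completeness conditions. Finally, we show that the minimax rate for common slopes is exactly $(\log\log n/\log n)^{1-2d/T}$. One estimator attains it without knowledge of the error distribution, and converges polynomially when that distribution is ordinary smooth.
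\end{abstract}

\newpage
\section{Introduction}

The two-way fixed effects (TWFE) estimator controls for unobserved individual characteristics by assuming that they shift the outcome by the same amount in every period. It owes much of its popularity to two properties. It needs only a few periods ($T$) when the number of individuals ($n$) is large, and it needs no model for the serial dependence of the errors.

The interactive effects (IE) model lets $q$ characteristics have time-varying coefficients. Bai (2009) and Moon and Weidner (2015) study it for large $T$. Short-panel estimators include those of Holtz-Eakin et al.\ (1988), Ahn et al.\ (2013), and Higgins (2021). Phillips and Williams (2024), whose paper is our starting point, show that projecting the effects on the regressors gives an IE estimator that keeps both properties of TWFE. All of these methods rest on linearity. The vector of an individual's $T$ effects lies in a $q$-dimensional subspace, so linear combinations of periods can remove it. Yet a single characteristic, such as ability, whose return is nonlinear and changes over time traces out a curve that typically spans $\R^T$. No linear combination removes it.

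One response is to let $T$ grow. Each individual's type can then be estimated, and the nonlinear effects can be handled by matching, by grouping, or by a growing number of linear factors (Zeleneev, 2020; Bonhomme et al., 2022; Freeman and Weidner, 2023). Nonparametric results for fixed $T$ restrict the time dimension instead. Evdokimov (2010) treats a scalar effect that enters monotonically, with errors that are serially independent or follow a simple time series model. Freyberger (2018), building on Hu and Schennach (2008), identifies nonlinear functions of a linear IE index under serial independence and completeness conditions. Arellano and Bonhomme (2012) obtain distributions of random coefficients under moving average restrictions, and Chernozhukov et al.\ (2013) assume time homogeneity. To our knowledge, it has not been known whether the functional form of the effects can be dropped while both properties of TWFE are kept.

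In this paper we show that it can, and we find how many periods are required. There are three results. First, if the effects have dimension $d$, common slopes on continuous regressors are always identified if and only if $T>2d$. What matters is the dimension of the set on which the effects lie, not the dimension of its linear span. Second, the same threshold governs the model $y_{it}=h_t(x_{it},\alpha_i)+\epsilon_{it}$ with unknown functions $h_t$. With $2d+1$ periods, the distribution of individual causal effects is identified if the response to the regressors is time-invariant and analytic. The distribution of marginal effects is also identified when the response varies freely over time, under a condition that holds for almost every polynomial model. Third, we find the exact minimax rate for common slopes. Unknown serial dependence does not affect that rate.

The proofs start from an identity that eliminates the error distribution. It is a version of the cross-relation used in blind channel identification (Xu et al., 1995). We combine it with entropy inequalities for sums, in the style of Tao (2010), applied at small scales as in R\'enyi (1959). The upper bound on the rate extrapolates characteristic functions from a neighborhood of the origin. Gassiat et al.\ (2022) use this idea for deconvolution with unknown noise, where they require the noise to split into two independent blocks. The lower bound uses moment matching, as in Wu and Yang (2020).

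The results have costs. The regressors of interest must vary continuously. The errors must be additive and must satisfy more than mean independence, so our model does not nest those cited above. And the optimal rate is logarithmic when the errors are Gaussian.

Section \ref{model} sets out the model and shows why mean independence is not enough. Section \ref{ident} contains the identification results, and Section \ref{estim} the estimator and its optimality. All proofs are in the appendices.

\section{The model and the failure of mean independence}\label{model}

We first consider
\begin{equation}\label{outcome}
y_i=X_i\beta_0+a_i+\epsilon_i\qquad(i=1,\ldots,n).
\end{equation}
Here $y_i$, $a_i$, and $\epsilon_i$ are $T\times1$ vectors of outcomes, individual effects, and errors, and $X_i$ is a $T\times K$ matrix with rows $x_{it}'$. Individuals are randomly sampled, and we usually drop the index $i$. The dependence between $a$ and $X$ is unrestricted. The errors need not have mean zero, so they absorb any time effects. Throughout, $|\cdot|$ is the Euclidean norm and a density is a Lebesgue density.

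Let
\[
e_G(a):=\inf_{c_1,\ldots,c_G\in\R^T}\Big(E\min_{g\le G}|a-c_g|^2\Big)^{1/2}
\]
be the error from approximating the population by $G$ groups. For a real number $d>0$, we say that $a$ has \emph{dimension at most $d$} if $\sup_{G\ge1}G^{1/d}e_G(a)<\infty$. This is the approximation property behind the large-$T$ estimator of Bonhomme et al.\ (2022). It holds if
\[
a_{it}=g_t(\alpha_i)\qquad(t=1,\ldots,T),
\]
where the $g_t$ are Lipschitz and $\alpha_i\in\R^d$ has a finite moment of some order above two (Graf and Luschgy, 2000, Section 6). The linear IE model is the case $g_t(\alpha)=\lambda_t'\alpha$, with $d=q$. A model with finitely many group-specific time paths has dimension at most $d$ for every $d>0$.

In the linear IE model it suffices that the errors have conditional mean zero. The next example shows that this is no longer so, even for $d=1$ and however large $T$ is.

\subsubsection*{Example 1.}
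Let $X$ be bounded and fix $b\ne0$. Choose a simplex in $\R^T$ that contains the support of $Xb$, and a polynomial curve $g$ such that $g(0),\ldots,g(T)$ are its vertices. Given $X$, draw $\alpha\in\{0,\ldots,T\}$ so that $E[g(\alpha)\mid X]=Xb$. Let $v$ be an independent standard normal vector, and set
\[
y=g(\alpha)+v=Xb+\{g(\alpha)-Xb+v\}.
\]
The first expression is a model with slope zero and a one-dimensional effect. The second is a model with slope $b$ and no effects. In each, the error has mean zero given the regressors and the effect.

\bigskip

We therefore impose one of the following two assumptions.
\begin{itemize}
\item[A1:] $\epsilon$ is independent of $(X,a)$, and its characteristic function $\varphi$ is nonzero on a dense subset of $\R^T$.
\item[A1$^\ast$:] $a$ is bounded, $\epsilon$ is independent of $a$ given $X$, and
\[
E\big(e^{\mathrm{i}u'\epsilon}\mid X\big)=\varphi(u)\exp\{\psi(u,X)\}.
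\]
Here $\varphi$ is a characteristic function, and $\psi(\cdot,X)$ is an entire function that vanishes, together with its gradient, at zero.
\end{itemize}
Neither assumption limits the strength or form of serial dependence, and neither requires the errors to have moments. Assumption A1$^\ast$ covers every error distribution that is independent of $(X,a)$. It also covers $\epsilon=w+\Sigma(X)^{1/2}v$, where $w$, $v$, and $(X,a)$ are independent, $w$ has any distribution, $v$ is standard normal, and $\Sigma(\cdot)$ is any covariance function. It thus permits any pattern of conditional heteroskedasticity.

A \emph{structure} consists of the unknown parameters or functions together with the joint distribution of the regressors, effects, and errors. Two structures are \emph{equivalent} if they generate the same distribution of $(X,y)$. Whenever we compare two structures, either both satisfy A1 or both satisfy A1$^\ast$. Their error distributions may differ.

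\section{Identification}\label{ident}

\subsection{An exchange identity}

The distribution of the errors is generally not identified, because any additive part of the effects that is independent of everything else can be moved into them. Hence we cannot begin by deconvolving the errors. Instead we cancel them between two candidate structures. Call $s:=y-\epsilon$ the signal.

\begin{lemma}\label{exchange}
Let $(X,s)$ and $(\wt X,\wt s)$ be independent draws of the regressors and the signal from two equivalent structures. Then $(X,\wt X,s+\wt s)$ and $(\wt X,X,s+\wt s)$ have the same distribution.
\end{lemma}

In words, the sum of the two signals does not reveal which regressor matrix came from which structure. This statement contains no errors, so it can be analyzed by counting dimensions.

\subsection{Common slopes}

Theorem \ref{common} allows a general regression function in place of $X\beta_0$.

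\begin{theorem}\label{common}
Consider the structures $y=m(X)+a+\epsilon$ in which $m$ is measurable, $a$ has dimension at most $d$, and A1 (or A1$^\ast$) holds.
\begin{itemize}
\item[(a)] Let two equivalent structures have regression functions $m$ and $\wt m$. Suppose that $J$ entries of $m(X)-\wt m(X)$ have a joint density, conditional on some event $\{X\in B\}$ of positive probability. Then $J\le2d$.
\item[(b)] Let $m(X)=X\beta$, where $X$ is a given affine function of a bounded random vector with a density. Then equivalent structures always have the same $\beta$ if and only if
\begin{equation}\label{rank}
\operatorname{rank}\operatorname{Var}(Xb)>2d\qquad\text{for all }b\ne0.
\end{equation}
If $X$ itself has a density, this condition is $T>2d$.
\end{itemize}
\end{theorem}

With $d=q$, condition (\ref{rank}) is the population form of the noncollinearity condition used for the linear IE model by Moon and Weidner (2015) and Higgins (2021). Nonlinear effects therefore require no additional periods. The order condition of Phillips and Williams (2024) is weaker because it is necessary for identification at a given parameter value, whereas (\ref{rank}) secures identification at all of them.

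To see the idea, subtract $\wt m(X)$ from $y$ and let $\Delta:=m(X)-\wt m(X)$. The sum of the signals becomes $\Delta+a+\wt a$. Given $X$, this sum varies only through the two effects. Given $\wt X$, it varies at least as much as $\Delta+a$. Lemma \ref{exchange} says that the two conditional distributions are the same. The proof turns this into the statement that, at every resolution, the entropy of $\Delta$ exceeds the combined entropies of $a$ and $\wt a$ by at most a constant.

Part (a) has two further consequences. Suppose $y_t=\mu(x_t)+a_t+\epsilon_t$, where $\mu$ is continuously differentiable on a connected open set $\mathcal X$ and $X$ has a positive density on $\mathcal X^T$. Then $\mu$ is identified up to a constant when $T>2d$. For otherwise we could take $B=U^T$, with $U$ an open set on which the gradient of $\mu-\wt\mu$ does not vanish.

Next suppose $y_t=\rho y_{t-1}+\beta x_t+a_t+\epsilon_t$, where $\beta\ne0$, the scalar regressors have a joint density, and the initial condition is absorbed in $a_1$ and $\epsilon_1$. The reduced form has a lower triangular coefficient matrix with entries $\beta\rho^{t-s}$. Two different matrices of this kind differ by a matrix of rank at least $T-1$. So when $T>2d+1$, state dependence is distinguished from both nonlinear heterogeneity and serial correlation.

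\subsubsection*{Example 1 revisited.}
If $X$ has a density and $T\ge3$, every structure with $d=1$ that satisfies A1 and fits the data has slope zero. The TWFE estimator converges to $b$. The information that identifies the slope is not in the conditional mean. Continuous variation in $X$ is essential: if $X$ takes finitely many values, $Xb$ is itself an admissible effect.

\subsection{Heterogeneous and time-varying causal effects}

Now let the individual effect also change the response to the regressors:
\begin{equation}\label{nonsep}
y_{it}=h_t(x_{it},\alpha_i)+\epsilon_{it}\qquad(t=1,\ldots,T).
\end{equation}
Assumptions A1 and A1$^\ast$ now apply with $\alpha$ in place of $a$. All structures are required to satisfy
\begin{itemize}
\item[A2:] $\alpha\in\R^d$, each $x_t$ lies in a connected open set $\mathcal X\subseteq\R^K$, and each $h_t$ is infinitely differentiable on $\mathcal X\times\R^d$.
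\end{itemize}
The next two assumptions concern only the true structure.
\begin{itemize}
\item[A3:] $X$ has a density conditional on $\alpha$.
\item[A4($t$):] $(X,\alpha)$ has a density, and $h_1,\ldots,h_T$ are real-analytic in $\alpha$. For almost every pair $(X,X^\circ)$ of independent draws of the regressors, the map
\begin{equation}\label{phi}
\Phi_t(\alpha,\alpha^\circ):=\big(h_s(x_s,\alpha)-h_s(x_s^\circ,\alpha^\circ)\big)_{s\ne t}
\end{equation}
from $\R^{2d}$ to $\R^{T-1}$ takes each value at most countably many times.
\end{itemize}
Assumption A3 says that the regressors vary among individuals of the same type. Assumption A4($t$) says that the difference between two individuals' signals in the other periods determines their types up to countably many possibilities.

Suppose two structures are defined on one probability space with a common $X$. We say that they \emph{agree in period $t$} if all partial derivatives of order one and higher of $h_t(\cdot,\alpha)$ and $\wt h_t(\cdot,\wt\alpha)$ coincide at $x_t$.

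\begin{theorem}\label{hetero}
Let the true structure satisfy A3. Any equivalent structure can be defined on the same probability space, with a common $X$, so that the following hold with probability one.
\begin{itemize}
\item[(a)] The two structures agree in all but at most $2d$ periods.
\item[(b)] Suppose that $T>2d$ and that both structures have the form $h_t(x,\alpha)=h(x,\alpha)+g_t(\alpha)$, with $h$ real-analytic in $x$. Then $h(\cdot,\alpha)-\wt h(\cdot,\wt\alpha)$ is constant on $\mathcal X$.
\item[(c)] The two structures agree in every period $t$ for which the true structure satisfies A4($t$).
\end{itemize}
Moreover, let $T>2d$, let $(X,\alpha)$ have a density, and fix positive bounds on the degrees in $x$ and in $\alpha$. Then Lebesgue-almost every collection of polynomials $h_1,\ldots,h_T$ within these bounds satisfies A4($t$) for all $t$.
\end{theorem}

Part (a) implies that the distribution of marginal effects in a randomly chosen period is determined to within $2d/T$ in total variation, with no restriction on how $h_t$ changes over time.

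Part (b) identifies the joint distribution of $X$ and all the individual causal effects $h(x,\alpha)-h(x^\ast,\alpha)$. In particular, it identifies the distribution of the correlated random coefficients in
\[
y_{it}=x_{it}'b(\alpha_i)+g_t(\alpha_i)+\epsilon_{it},
\]
where the functions $b$ and $g_t$ are unknown.

Part (c) identifies the distribution of the marginal effects $\partial h_t(x_t,\alpha)/\partial x$ given $X$, period by period. The competing structures range over all smooth models, even when the true one is polynomial. Parts (a) and (b) need only an upper bound $d$, whereas A4($t$) requires that the true effect use all $d$ dimensions.

The number $2d$ in parts (a) and (b) cannot be lowered.

\subsubsection*{Example 2.}
Let $K=1$, and let $X$ be bounded with a density. Let $P_1$ and $P_2$ be the coordinate projections on two disjoint sets of at most $d$ periods each. Let $\xi$ be uniform on $[0,1]^T$ and $v$ standard normal, with $X$, $\xi$, and $v$ independent. Then
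\[
(P_1+P_2)X+P_1(\xi-X)+\{P_2\xi+v\}=P_2(\xi+X)+\{P_1\xi+v\}.
\]
Take the terms in braces as errors. Each side is a linear IE model with at most $d$ factors that satisfies A1, A1$^\ast$, A2, and A3. In the selected periods the slope is one on the left and zero on the right. We can select $\min(T,2d)$ periods.

\section{Estimation}\label{estim}

\subsection{A minimum distance estimator}

Return to model (\ref{outcome}). Fix $L\ge1$ and let $\mathcal P$ be the class of structures that satisfy
\begin{itemize}
\item[A5:] $\epsilon$ is independent of $(X,a)$;
\item[A6:] $X$ has entries in $[-1,1]$ and a density bounded by $L$; and
\item[A7:] $|\beta|\le L$, $|a|\le L$, and $e_G(a)\le LG^{-1/d}$ for all $G\ge1$.
\end{itemize}
The class places no restriction on the distribution of $\epsilon$.

For two distributions $P$ and $Q$ of $(X,y)$, with characteristic functions $\wh P$ and $\wh Q$, set
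\[
D(P,Q)^2:=\int|\wh P(\omega)-\wh Q(\omega)|^2\,w(\omega)\,d\omega,
\]
where $w$ is the probability density on $\R^{TK+T}$ proportional to $(1+|\omega|)^{-(TK+T+1)}$. We use the same letter for a structure and for the distribution it generates.

Let $P_n$ be the empirical distribution. The estimator $\wh\beta$ is the slope of a structure $Q\in\mathcal P$ that minimizes $D(P_n,Q)$ to within $n^{-1/2}$.\footnote{To make the choice measurable, take the first such structure in a fixed sequence that is dense in $\mathcal P$ for $D$.} For $\gamma\in(0,1)$, the associated confidence set is
\[
\mathcal B_n:=\big\{\text{slopes of structures }Q\in\mathcal P\text{ with }D(P_n,Q)\le(n\gamma)^{-1/2}\big\}.
\]
We use these procedures to establish what is statistically possible. We do not claim that they are easy to compute.

\subsection{Large sample properties}

\begin{theorem}\label{upper}
Assume that $T>2d$, that $n\ge3$, and that the true structure is in $\mathcal P$. Assume also one of the following, for constants $M$ and $\kappa\ge0$.
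\begin{itemize}
\item[(i)] $E|\epsilon|\le M$. In this case set $r_n:=\log\log n/\log n$.
\item[(ii)] $|\varphi(u)|\ge M^{-1}(1+|u|)^{-\kappa}$ for all $u$. In this case set $r_n:=n^{-1/\nu}$, where $\nu:=2\kappa+2TK+T+3$.
\end{itemize}
Then
\[
E|\wh\beta-\beta_0|\le C\,r_n^{\,1-2d/T}.
\]
Moreover, with probability at least $1-\gamma$, the set $\mathcal B_n$ contains $\beta_0$ and lies within $C_\gamma r_n^{\,1-2d/T}$ of it. The constant $C$ depends only on $(T,K,d,L,M,\kappa)$, and $C_\gamma$ depends also on $\gamma$.
\end{theorem}

Neither $\wh\beta$ nor $\mathcal B_n$ uses $M$ or $\kappa$. Case (ii) covers, for example, linear transformations of independent Laplace or gamma variables. We do not claim that its exponent is the best possible. The rate in case (i) is the best possible, even if the errors are known to be standard normal.

\begin{theorem}\label{lower}
Assume $T>2d$. Let $\mathcal P_0$ consist of the structures in $\mathcal P$ for which $X$ is uniform on $[0,1]^{T\times K}$ and $\epsilon\sim N(0,I_T)$. There is a $c>0$ such that, for all large $n$, every estimator $\check\beta$ satisfies
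\[
\sup_{\mathcal P_0}E|\check\beta-\beta|\ge c\left(\frac{\log\log n}{\log n}\right)^{1-2d/T}.
\]
\end{theorem}

The exponent vanishes exactly at the identification threshold. It may be larger for smaller classes of effects, but finite smoothness does not restore a polynomial rate under Gaussian errors. If $a=g(\alpha)$ with $\alpha\in[0,1]$, and $g$ and its first $k$ derivatives are bounded by one, the risk is still at least a multiple of $(\log\log n/\log n)^{1+kT}$. This is shown at the end of Appendix A.5.

Theorem \ref{upper} also extends the idea of Phillips and Williams (2024) of testing whether TWFE is consistent. Reject that hypothesis when $\mathcal B_n$ is disjoint from the usual $1-\gamma$ confidence region for the probability limit of the TWFE estimator. Whenever that region is asymptotically valid and shrinks to a point, the test has asymptotic level at most $2\gamma$. Against any fixed structure covered by Theorem \ref{upper} for which TWFE is inconsistent, its limiting power is at least $1-\gamma$.

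\section{Conclusion}

A linear factor structure is not needed to control for time-varying unobserved heterogeneity in a short panel. If the regressors are continuous and the errors are independent of the regressors and the effects, $2d+1$ periods identify common slopes in the presence of any $d$-dimensional effect, whatever the serial dependence of the errors. Under the conditions of Theorem \ref{hetero}, the same number of periods identifies distributions of heterogeneous causal effects. What linearity provides is the root-$n$ rate and the sufficiency of mean independence. Theorem \ref{lower} and Example 1 show that neither survives without it.

\newpage
\section*{Appendix A: Proofs}

The letter $C$ denotes a constant whose value may change from line to line.

\subsection*{A.1 $\;$ Lemma \ref{exchange} proof}

Let $f_x$ and $\wt f_x$ be the conditional characteristic functions of the two signals when the regressor matrix equals $x$. The matrices $X$ and $\wt X$ are independent and identically distributed. Given $(X,\wt X)=(x,z)$, the sum $s+\wt s$ has characteristic function $f_x\wt f_z$. It therefore suffices to show that
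\begin{equation}\label{cross}
f_x\wt f_z=\wt f_xf_z
\end{equation}
for all $x$ and $z$ in a set of probability one.

Under A1, equivalence gives $f_x\varphi=\wt f_x\wt\varphi$ for almost every $x$. Hence
\[
f_x\wt f_z\varphi=\wt f_x\wt f_z\wt\varphi=\wt f_xf_z\varphi .
\]
Thus (\ref{cross}) holds on a dense set, and by continuity everywhere.

Under A1$^\ast$, equivalence gives $f_x\varphi e^{\psi(\cdot,x)}=\wt f_x\wt\varphi e^{\wt\psi(\cdot,x)}$ for almost every $x$. Since $\varphi$ and $\wt\varphi$ are nonzero near the origin, we have there
\begin{equation}\label{crosschi}
f_x\wt f_z\,e^{\chi}=\wt f_xf_z,\qquad
\chi:=\psi(\cdot,x)-\wt\psi(\cdot,x)-\psi(\cdot,z)+\wt\psi(\cdot,z).
\end{equation}
The signals are bounded given the regressors, so $f_x\wt f_z$ and $\wt f_xf_z$ are entire functions of exponential type. Hence (\ref{crosschi}) holds on all of $\mathbb C^T$. Fix $u\in\R^T$ and restrict these two functions to the line $\{\zeta u:\zeta\in\mathbb C\}$. The restrictions have order at most one, equal one at $\zeta=0$, and have the same zeros with multiplicities. By Hadamard's factorization theorem, their ratio $e^{\chi(\zeta u)}$ equals $e^{c\zeta}$ for some constant $c$. The gradient of $\chi$ vanishes at zero, so $c=0$. This proves (\ref{cross}).

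\subsection*{A.2 $\;$ Theorem \ref{common} proof}

Fix $r\in(0,1]$. For a random vector $V$, write $[V]$ for $\lfloor V/r\rfloor$, taken entry by entry. Let $H$ denote Shannon entropy and $I$ mutual information.

A random vector $Z$ in $\Z^p$ satisfies $H(Z)\le E\sum_j|Z_j|+p$. This follows from Gibbs' inequality, applied with the distribution proportional to $\exp(-\sum_j|z_j|)$. Applying it to $[V]-[V^\ast]$ shows that
\begin{equation}\label{cont}
E|V-V^\ast|\le C_0r\quad\text{implies}\quad H([V])\le H([V^\ast])+C,
\end{equation}
where $C$ depends only on $C_0$ and the length of the vectors. If $a$ has dimension at most $d$, we can apply (\ref{cont}) with $V=a$ and with a vector $V^\ast$ that takes $\lceil r^{-d}\rceil$ values. This gives
\begin{equation}\label{entdim}
H([a])\le d\log(1/r)+C,
\end{equation}
where $C$ depends only on $T$ and $\sup_GG^{1/d}e_G(a)$.

\begin{lemma}\label{entropy}
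Let $(X,a)$ and $(\wt X,\wt a)$ be independent. Let $\Delta\in\R^T$ and $W$ be functions of $X$, let $\wt W$ be a function of $\wt X$, and set $S:=\Delta+a+\wt a$. If $H([a])$, $H([\wt a])$, and $H([\Delta]\mid W)$ are finite, then
\[
H([\Delta])\le H([a])+H([\wt a])+2H([\Delta]\mid W)+H([S]\mid\wt W)-H([S]\mid W)+T\log12 .
\]
\end{lemma}

\noindent\emph{Proof.} The integer part of a sum of $k$ numbers exceeds the sum of their integer parts by one of $k$ possible amounts. Hence
\begin{equation}\label{e1}
H([S]\mid W)\le H([\Delta]\mid W)+H([a]\mid W)+H([\wt a])+T\log3<\infty .
\end{equation}
We may assume that $H([S]\mid\wt W)$ is finite. Let $A:=\Delta+a$. Since $A$ is independent of $(\wt X,\wt a)$,
\begin{equation}\label{e2}
\begin{split}
H([A])=H([A]\mid\wt X,\wt a)&\le H([S]\mid\wt X,\wt a)+T\log2\\
&\le H([S]\mid\wt W)+T\log2 .
\end{split}
\end{equation}
By the chain rule, $I(W;[\Delta])\le I(W;[a])+H([\Delta]\mid[a])$. Also $H([\Delta]\mid[a])\le H([A])+T\log2$. Therefore
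\begin{equation}\label{e3}
H([\Delta])-H([\Delta]\mid W)\le H([a])-H([a]\mid W)+H([A])+T\log2 .
\end{equation}
Add (\ref{e1}), (\ref{e2}), and (\ref{e3}). The terms $H([a]\mid W)$ and $H([A])$ cancel, and the lemma follows. \hfill$\square$

\medskip
\emph{Part (a).} Conditioning on $\{X\in B\}$ preserves equivalence and the assumption on the errors. It multiplies $e_G$ by at most $\Pr(X\in B)^{-1/2}$. We may therefore assume that $\Pr(X\in B)=1$.

Subtracting $\wt m(X)$ from $y$ also preserves equivalence. The signals become $\Delta+a$ and $\wt a$, where $\Delta:=m(X)-\wt m(X)$. By Lemma \ref{exchange}, $(X,S)$ and $(\wt X,S)$ have the same distribution. Lemma \ref{entropy}, with $W=X$ and $\wt W=\wt X$, and (\ref{entdim}) now give
\begin{equation}\label{up}
H([\Delta])\le H([a])+H([\wt a])+T\log12\le2d\log(1/r)+C .
\end{equation}

Let $\Delta_J$ collect the $J$ entries that have a joint density $f$. For large $F$, let $\pi:=\Pr(f(\Delta_J)\le F)>0$. Conditional on this event, each value of $[\Delta_J]$ has probability at most $Fr^J/\pi$. Since conditioning reduces entropy,
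\[
H([\Delta])\ge\pi\{J\log(1/r)-\log(F/\pi)\}.
\]
Comparing with (\ref{up}) as $r\to0$ gives $\pi J\le2d$. Letting $F\to\infty$ gives $J\le2d$.

\medskip
\emph{Part (b), sufficiency.} Let $b\ne0$ be the difference between the slopes of two equivalent structures. Write $Xb=c+Vz$, where $z$ has a density. The rank $J$ of $\operatorname{Var}(Xb)$ is the rank of $V$, and the entries of $Xb$ that correspond to $J$ independent rows of $V$ have a joint density. Part (a) gives $J\le2d$, contrary to (\ref{rank}).

\medskip
\emph{Part (b), necessity.} Suppose that $b\ne0$ and that $\operatorname{Var}(Xb)$ has rank $J\le2d$. If $J=0$, then $Xb$ is constant and can be absorbed in the effect. Otherwise, since $X$ is bounded, we can write $Xb=c+Vz$ with $z\in[0,1)^J$ a function of $X$.

Split $z=z^e+z^o$, where the entries of $z^e$ keep the binary digits of $z$ in even positions and those of $z^o$ keep the digits in odd positions. For every $j\ge0$, each of these two vectors lies in a union of $2^{jJ}$ cubes of side $4^{-j}$. Hence $Vz^e$ and $Vz^o$ have dimension at most $J/2\le d$. The structure with slope $b$ and effect $-c-Vz^e$ has the same signal as the structure with slope zero and effect $Vz^o$. With independent standard normal errors, the two are equivalent and satisfy both A1 and A1$^\ast$.

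\subsection*{A.3 $\;$ Theorem \ref{hetero} proof}

We use the following consequence of the implicit function theorem.

\begin{quote}
($\dagger$) Let $F$ be a smooth vector-valued function on a manifold of dimension $N$. The set on which $F=0$ and the derivative of $F$ has rank at least $\rho$ is covered by countably many submanifolds of dimension $N-\rho$. Its image under a smooth map into $\R^p$ is therefore Lebesgue-null if $p>N-\rho$.
\end{quote}

\emph{The common probability space.} Let $\mathbf h(X,\alpha)$ be the vector with entries $h_t(x_t,\alpha)$. Draw $(X,\alpha)$ from the true structure and, independently, $(X^\circ,\wt\alpha^\circ)$ from the equivalent one. Consider the triple
\[
\big(X,\;X^\circ,\;\mathbf h(X,\alpha)+\wt{\mathbf h}(X^\circ,\wt\alpha^\circ)\big).
\]
By Lemma \ref{exchange}, it has the same distribution as the triple in a second experiment, in which the first individual comes from the equivalent structure and the second from the true one. Draw $(\wt\alpha,\alpha^\circ)$ from the conditional distribution of the two effects in that second experiment, given the realized triple. Then $(X,\wt\alpha)$ has its distribution under the equivalent structure, and almost surely
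\begin{equation}\label{ft}
f_t:=h_t(x_t,\alpha)-\wt h_t(x_t,\wt\alpha)-h_t(x_t^\circ,\alpha^\circ)+\wt h_t(x_t^\circ,\wt\alpha^\circ)=0\qquad(t=1,\ldots,T).
\end{equation}
The errors can be drawn afterwards and play no further role.

Regard $f_t$ as a smooth function of its arguments, and let $\partial^j$ denote differentiation in $x_t$ with multi-index $j$. If the structures do not agree in period $t$, some derivative of $f_t$ in $x_t$ is nonzero at the realized point. Take one of lowest order. By (\ref{ft}) this order is positive. So there is a multi-index $j$, possibly zero, such that
\begin{equation}\label{simple}
\partial^jf_t=0\qquad\text{and}\qquad\nabla_{x_t}\partial^jf_t\ne0 .
\end{equation}

\emph{Part (a).} Condition on $(\alpha,X^\circ,\wt\alpha^\circ)$. By A3 and independence, $X$ has a conditional density. Fix a set $\mathcal J$ of $2d+1$ periods and a multi-index $j_t$ for each $t\in\mathcal J$. Consider $F:=(\partial^{j_t}f_t)_{t\in\mathcal J}$ as a function of the $TK+2d$ variables $(X,\wt\alpha,\alpha^\circ)$.

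Each entry of $F$ involves a different row of $X$. Hence the derivative of $F$ has rank $2d+1$ wherever (\ref{simple}) holds for all $t\in\mathcal J$. By ($\dagger$), the matrices $X$ at which this happens for some $(\wt\alpha,\alpha^\circ)$ form a null subset of $\R^{TK}$. There are countably many choices of $\mathcal J$ and the $j_t$. Disagreement in $2d+1$ periods therefore has conditional probability zero.

\medskip
\emph{Part (b).} Since $T>2d$, the structures almost surely agree in some period $t$. All derivatives of positive order of the analytic function $h(\cdot,\alpha)-\wt h(\cdot,\wt\alpha)$ then vanish at $x_t$. As $\mathcal X$ is connected, the function is constant.

\medskip
\emph{Part (c).} Condition on $(x_s)_{s\ne t}$, $X^\circ$, and $\wt\alpha^\circ$. Then $(x_t,\alpha)$ has a density on $\R^{K+d}$. The map $\Phi_t$ in (\ref{phi}) is now fixed, and almost surely it is analytic with countable fibers.

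We claim that $\R^{2d}$ is covered by countably many analytic submanifolds on each of which $\Phi_t$ is an immersion. We prove this for any analytic submanifold of $\R^{2d}$, by induction on its dimension $k$. The case $k=0$ is trivial. For $k\ge1$, it suffices to treat one connected chart. The maximal rank of $\Phi_t$ on the chart is $k$, because otherwise the constant rank theorem would give an uncountable fiber. So some $k\times k$ minor of the derivative is a nonzero analytic function, and $\Phi_t$ is an immersion wherever this minor does not vanish. Each zero of the minor is a regular zero of the minor or of one of its partial derivatives. The zeros are thus covered by countably many analytic submanifolds of dimension $k-1$, and the claim follows.

Fix a submanifold $\mathcal Z$ in this cover and a multi-index $j$. Consider
\[
F:=\big((f_s)_{s\ne t},\;\partial^jf_t\big)
\]
as a function of $(x_t,(\alpha,\alpha^\circ),\wt\alpha)\in\mathcal X\times\mathcal Z\times\R^d$. The first block equals $\Phi_t(\alpha,\alpha^\circ)$ plus a function of $\wt\alpha$. It does not involve $x_t$, and its derivative along $\mathcal Z$ has rank $\dim\mathcal Z$. So wherever (\ref{simple}) holds, the derivative of $F$ has rank at least $\dim\mathcal Z+1$.

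By ($\dagger$), the zeros of $F$ that satisfy (\ref{simple}) lie on countably many submanifolds of dimension $K+d-1$. Their projection on $(x_t,\alpha)\in\R^{K+d}$ is null. A countable union over $\mathcal Z$ and $j$ shows that disagreement in period $t$ has conditional probability zero.

\medskip
\emph{Polynomial models.} Let $\ell$ be the bound on the degree in $\alpha$. Fix $t$, and select $2d$ of the $T-1$ entries of $\Phi_t$. Their terms of degree $\ell$ are $2d$ forms in the $2d$ variables $(\alpha,\alpha^\circ)$. The resultant of these forms vanishes exactly when they have a common nonzero complex root. It is a polynomial in $(X,X^\circ)$ and the coefficients of $h_1,\ldots,h_T$.

This polynomial is not identically zero. Indeed, if $x_s\ne x_s^\circ$, then $h_s(x_s,\cdot)$ and $h_s(x_s^\circ,\cdot)$ can be any two polynomials of degree at most $\ell$. So the forms can be made the $\ell$th powers of the $2d$ variables. It follows that, for almost all coefficients, the resultant is nonzero for almost all $(X,X^\circ)$. When it is nonzero, any system that sets the selected entries equal to constants has no solutions at infinity, and hence has finitely many solutions. This verifies A4($t$).

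\subsection*{A.4 $\;$ Theorem \ref{upper} proof}

Let $P$ be the true structure. Let $Q\in\mathcal P$ have slope $\wt\beta$ and satisfy $D(P,Q)\le\delta$. We first bound $b:=\beta_0-\wt\beta$ in terms of $\delta$.

\medskip
\emph{An approximate exchange identity.} Draw $(X,s)$ from $P$ and $(\wt X,\wt s)$ from $Q$ independently. Let $f(\omega,u)$ and $\wt f(\omega,u)$ be their joint characteristic functions, with $\omega\in\R^{TK}$ and $u\in\R^T$. By A5,
\[
R:=\wh P-\wh Q=f\varphi-\wt f\wt\varphi .
\]
Let $\sigma$ be the distribution of $(X,\wt X,s+\wt s)$ minus that of $(\wt X,X,s+\wt s)$. Both distributions are supported in a fixed ball, and
\begin{equation}\label{approx}
\begin{split}
\wh\sigma(\omega_1,\omega_2,u)\,\varphi(u)&=\{f(\omega_1,u)\wt f(\omega_2,u)-f(\omega_2,u)\wt f(\omega_1,u)\}\,\varphi(u)\\
&=R(\omega_1,u)\wt f(\omega_2,u)-R(\omega_2,u)\wt f(\omega_1,u).
\end{split}
\end{equation}
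Let $\|\cdot\|_U$ denote the $L^2$ norm on the cube of half-width $U$ centered at zero. Let $\mathcal W(\sigma)$ be the Wasserstein distance of order one between the two distributions.

In case (i), $|\varphi(u)|\ge1/2$ for $|u|\le1/(2M)$. So (\ref{approx}) gives $\|\wh\sigma\|_c\le C\delta$ for a fixed $c\in(0,1]$. By Lemma \ref{wass}(b) in Appendix B, for small $\delta$ we have $\mathcal W(\sigma)\le Cr$ with
\[
r:=\log\log(1/\delta)/\log(1/\delta).
\]
In case (ii), (\ref{approx}) and the form of $w$ give, for $U\ge1$,
\[
\|\wh\sigma\|_U^2\le C\,U^{2\kappa}\,U^{TK}\,U^{TK+T+1}\delta^2=CU^{\nu-2}\delta^2 .
\]
For $\delta\le1$, take $U=\delta^{-2/\nu}$ in Lemma \ref{wass}(a). This gives $\mathcal W(\sigma)\le Cr$ with $r:=\delta^{2/\nu}$.

\medskip
\emph{The entropy bound.} Discretize at this scale $r$, and set
\[
S:=s+\wt s-(X+\wt X)\wt\beta=Xb+a+\wt a .
\]
The subtracted term is Lipschitz and symmetric in $(X,\wt X)$. Hence the distributions of $(X,S)$ and $(\wt X,S)$ are within $Cr$ in Wasserstein distance. Applying (\ref{cont}) in both directions, to these pairs and to their first components, yields
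\[
\big|H([S]\mid[\wt X])-H([S]\mid[X])\big|\le C .
\]
Also $H([Xb]\mid[X])\le C$, because $|b|\le2L$. Lemma \ref{entropy}, with $W=[X]$ and $\wt W=[\wt X]$, and (\ref{entdim}) therefore give
\[
H([Xb])\le2d\log(1/r)+C .
\]
If $b\ne0$, some entry of $b$ has absolute value at least $|b|/\sqrt K$. By A6, $Xb$ then has a density bounded by $C|b|^{-T}$, so that $H([Xb])\ge T\log(|b|/r)-C$. Combining the two bounds, we get
\begin{equation}\label{modulus}
|b|\le C\,r^{1-2d/T}.
\end{equation}

\emph{Conclusion.} Each value of the empirical characteristic function has variance at most $1/n$. Hence $E\,D(P_n,P)^2\le1/n$. The fitted structure lies within $\delta_n:=2D(P_n,P)+n^{-1/2}$ of $P$, and $E\delta_n^2\le9/n$.

In case (i), $\delta_n\le n^{-1/4}$ except on an event of probability at most $9n^{-1/2}$, on which $|b|\le2L$. In case (ii), (\ref{modulus}) holds for every $\delta>0$ because $|b|\le2L$, and its right-hand side is concave in $\delta$. The risk bound follows in both cases, with small $n$ absorbed in the constant.

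Finally, by Markov's inequality, $D(P_n,P)\le(n\gamma)^{-1/2}$ with probability at least $1-\gamma$. On this event $\beta_0\in\mathcal B_n$, and (\ref{modulus}) applies to every member of $\mathcal B_n$ with $\delta=2(n\gamma)^{-1/2}$.

\subsection*{A.5 $\;$ Theorem \ref{lower} proof}

We construct two structures in $\mathcal P_0$ that differ in the first slope and have all other slopes equal to zero. Write $x_t\in[0,1)$ for the first regressor in period $t$.

Let $N$ be the smallest odd integer above $3\log n/\log\log n$. Let $J\ge0$ be the largest integer with $G_0:=2^{JT}\le N^d$. For a small constant $c_0>0$, set
\[
r:=c_0/N\qquad\text{and}\qquad b:=4^Jr .
\]
Then $(c_0/4)N^{-(1-2d/T)}\le b\le c_0$. Fix an even integer $p\ge3+2T/d$, and let $f$ be the function that Lemma \ref{spline} in Appendix B provides for $p$ and $N$. The constants $C$ below do not depend on $c_0$ or $n$.

\medskip
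\emph{The two structures.} Write
\[
4^Jx_t=k_t+l_t+\theta_t,\qquad\theta_t\in[0,1),
\]
where the integers $k_t$ and $l_t$ keep the binary digits of $\lfloor4^Jx_t\rfloor$ in even and in odd positions, respectively. Each takes at most $2^J$ values. Given $X$, draw integers $Z_t$ and $\wt Z_t$, independently over $t$, with
\[
\Pr(Z_t=j\mid X)=f(j+\theta_t)\qquad\text{and}\qquad\Pr(\wt Z_t=j\mid X)=f(j).
\]
The first structure has slope $b$ and effects $a_t=r(Z_t-k_t)$. The second has slope zero and effects $\wt a_t=r(\wt Z_t+l_t)$. Their signals in period $t$ are
\begin{equation}\label{signals}
rl_t+r(Z_t+\theta_t)\qquad\text{and}\qquad rl_t+r\wt Z_t .
\end{equation}

\emph{Membership in $\mathcal P_0$.} We check A7 for $a$; the argument for $\wt a$ is the same. Since $|Z_t|\le CN$ and $k_t<4^J\le N$, we have $|a|\le Cc_0$. By Lemma \ref{spline}, $\Pr(Z_t=j)\le C(1+|j|)^{-p}$.

Suppose $G\ge G_0$. Let $\rho\ge0$ be the largest integer with $(2\rho+1)^TG_0\le G$, so that $1+\rho\ge(G/G_0)^{1/T}/3$. Clipping each $Z_t$ to $[-\rho,\rho]$ gives an approximation to $a$ that takes at most $G$ values. Because $rG_0^{1/d}\le c_0$,
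\[
e_G(a)^2\le Cr^2(1+\rho)^{3-p}\le Cr^2(G/G_0)^{-2/d}\le Cc_0^2G^{-2/d}.
\]

Suppose instead that $G<G_0$. Choose $j<J$ with $2^{jT}\le G<2^{(j+1)T}$. Replace each $Z_t$ by zero, and keep only the leading $j$ of the $J$ free digits of each $k_t$. The result takes at most $G$ values. Since $T/d>2$,
\[
e_G(a)\le Cr4^{J-j}\le Cr\,2^{(J-j)T/d}\le Cc_0\,2^{-jT/d}\le Cc_0G^{-1/d}.
\]
Thus A7 holds if $c_0$ is small enough.

\medskip
\emph{The distance between the structures.} By Lemma \ref{spline}, given $X$, the variables $r(Z_t+\theta_t)$ and $r\wt Z_t$ in (\ref{signals}) have the same first $N$ moments. For small $c_0$ both lie in $[-1,1]$. Let $\mu_j$ and $\wt\mu_j$ be their $j$th moments, and let $g$ and $\wt g$ be their densities after a standard normal error is added. With $\phi$ the standard normal density, the Cauchy--Schwarz inequality and an expansion in Hermite polynomials give
\[
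\Big(\int|g-\wt g|\Big)^2\le\int\frac{(g-\wt g)^2}{\phi}=\sum_{j>N}\frac{(\mu_j-\wt\mu_j)^2}{j!}\le\frac4{N!}.
\]
Given the regressors, all $nT$ outcomes are independent in each structure. The total variation distance $\tau_n$ between the two samples is therefore at most $nT/\sqrt{N!}$. This tends to zero, because $\log N!=(3+o(1))\log n$.

For any estimator, the risks at the two structures sum to at least $b(1-\tau_n)$. The theorem follows from the lower bound on $b$.

\medskip
\emph{Smooth scalar effects.} To verify the remark after Theorem \ref{lower}, repeat the construction with $J=0$ and $b=r=c_0N^{-1-kT}$. Both effects then take values in a set $\{c_1,\ldots,c_G\}$ with $G\le CN^T$ and $|c_j|\le CNr$. Let $\eta$ be a smooth function supported in $(-1/2,1/2)$ with $\eta(0)=1$. The curve $g(\alpha):=\sum_jc_j\eta(G\alpha-j)$, $\alpha\in[0,1]$, passes through all of these points. The curve and its first $k$ derivatives are bounded by $CNrG^k\le Cc_0$. The bound on $\tau_n$ is unchanged.

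\section*{Appendix B}

This appendix proves the two analytic lemmas used in A.4 and A.5.

\begin{lemma}\label{wass}
Let $\sigma$ be the difference of two probability measures supported in a fixed ball of $\R^p$ centered at zero, and fix $c\in(0,1]$.
\begin{itemize}
\item[(a)] For $U\ge1$, $\mathcal W(\sigma)\le C(U^{-1}+\|\wh\sigma\|_U)$.
\item[(b)] If $\|\wh\sigma\|_c\le\delta$ and $\delta$ is small enough, then $\mathcal W(\sigma)\le C\log\log(1/\delta)/\log(1/\delta)$.
\end{itemize}
The constants, and the threshold for $\delta$, depend only on $p$, $c$, and the radius of the ball.
\end{lemma}

\noindent\emph{Proof.} (a) By Kantorovich duality, $\mathcal W(\sigma)$ is the supremum of $\int g\,d\sigma$ over 1-Lipschitz functions $g$ with $g(0)=0$. After multiplying by a cutoff function that equals one on the ball, we may assume that $g$ is $C$-Lipschitz, is supported in a fixed compact set, and has $L^2$ norm at most $C$.

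Let $\eta$ be a probability density with a finite first moment whose Fourier transform vanishes outside $[-1,1]^p$. One example is proportional to $\prod_j\{\sin(v_j/4)/v_j\}^4$. Set $\eta_U(v):=U^p\eta(Uv)$. Then $\sup|g-g\ast\eta_U|\le C/U$. By Parseval's identity and the Cauchy--Schwarz inequality, $|\int g\ast\eta_U\,d\sigma|\le C\|\wh\sigma\|_U$. This proves (a).

(b) Let $\Pi$ be the Taylor polynomial of $\wh\sigma$ at zero of degree $N-1$. Since $\sigma$ has bounded support and $N!\ge(N/e)^N$, for every $U>0$ we have
\[
|\wh\sigma-\Pi|\le(CU/N)^N\qquad\text{on }[-U,U]^p .
\]
In particular, $\|\Pi\|_c\le\delta+(C/N)^N$.

Expand $\Pi$ in products of Legendre polynomials that are orthonormal on $[-c,c]^p$. At most $N^p$ products have total degree below $N$, and each is bounded by $(CU)^N$ on $[-U,U]^p$ when $U\ge1$. Fixed powers of $N$ can be absorbed in $C^N$. Hence there is a constant $C_1\ge1$ such that, for $1\le U\le N$,
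\[
\|\wh\sigma\|_U\le(C_1N)^N\delta+(C_1U/N)^N .
\]
Take $N=\lfloor\log(1/\delta)/\{2\log\log(1/\delta)\}\rfloor$ and $U=N/(2C_1)$. For small $\delta$ we have $U\ge1$ and $C_1N\le\log(1/\delta)$. The right-hand side is then at most $\delta^{1/2}+2^{-N}$, and part (a) gives $\mathcal W(\sigma)\le C/N$. \hfill$\square$

\begin{lemma}\label{spline}
For every even $p\ge2$ there is a constant $C$ with the following property. For every odd $N\ge1$ there is a function $f\ge0$ on $\R$ such that
\begin{itemize}
\item[(a)] $f(v)=0$ for $|v|\ge(p+1)N/2$, and $f(v)\le C(1+|v|)^{-p}$ for all $v$;
\item[(b)] for $l=0,\ldots,N$, the sum $\sum_{j\in\Z}f(j+\theta)(j+\theta)^l$ does not depend on $\theta$, and it equals one for $l=0$.
\end{itemize}
\end{lemma}

\noindent\emph{Proof.} Let $M:=(p+1)N$. Let $B$ be the density of the sum $S_M$ of $M$ independent uniform variables on $[-1/2,1/2]$, that is, the B-spline of Schoenberg (1946). Its Fourier transform has a zero of order $M$ at every nonzero multiple of $2\pi$. So if $\Pi$ is a polynomial of degree below $M$, all nonconstant Fourier coefficients of the continuous periodic function $\theta\mapsto\sum_jB(j+\theta)\Pi(j+\theta)$ vanish. That is,
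\begin{equation}\label{quad}
\sum_{j\in\Z}B(j+\theta)\Pi(j+\theta)=\int B\,\Pi\qquad\text{for all }\theta .
\end{equation}

Because $N$ is odd,
\[
k(v):=\frac{\sin\{N\arcsin(v/M)\}}{Nv/M}
\]
coincides on $[-M,M]$ with a polynomial of degree $N-1$. Set $f:=Bk^p/\int Bk^p$. Since $p(N-1)+N<M$, part (b) follows from (\ref{quad}).

For part (a), note that $B$ vanishes for $|v|\ge M/2$ and is maximized at zero. On its support, $|k(v)|\le\min\{1,(p+1)/|v|\}$. For $|v|\le1$ we have $N|\arcsin(v/M)|\le\pi/2$, so that $k(v)\ge2/\pi$. Finally,
\[
\int_{-1}^1B=\Pr(|S_M|\le1)\ge\Pr(|S_{M-1}|\le1/2)=B(0).
\]
Hence $\int Bk^p\ge(2/\pi)^pB(0)$, and $f(v)\le(\pi/2)^p\min\{1,(p+1)/|v|\}^p$. \hfill$\square$

\section*{References}
\begin{list}{}{\leftmargin=2em\itemindent=-2em\itemsep=0pt}
\item Ahn, S. C., Y. H. Lee, and P. Schmidt (2013). Panel data models with multiple time-varying individual effects. \emph{Journal of Econometrics} 174, 1--14.
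\item Arellano, M., and S. Bonhomme (2012). Identifying distributional characteristics in random coefficients panel data models. \emph{Review of Economic Studies} 79, 987--1020.
\item Bai, J. (2009). Panel data models with interactive fixed effects. \emph{Econometrica} 77, 1229--1279.
\item Bonhomme, S., T. Lamadon, and E. Manresa (2022). Discretizing unobserved heterogeneity. \emph{Econometrica} 90, 625--643.
\item Chernozhukov, V., I. Fern\'andez-Val, J. Hahn, and W. Newey (2013). Average and quantile effects in nonseparable panel models. \emph{Econometrica} 81, 535--580.
\item Evdokimov, K. (2010). Identification and estimation of a nonparametric panel data model with unobserved heterogeneity. Working paper.
\item Freeman, H., and M. Weidner (2023). Linear panel regressions with two-way unobserved heterogeneity. \emph{Journal of Econometrics} 237, 105498.
\item Freyberger, J. (2018). Non-parametric panel data models with interactive fixed effects. \emph{Review of Economic Studies} 85, 1824--1851.
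\item Gassiat, \'E., S. Le Corff, and L. Leh\'ericy (2022). Deconvolution with unknown noise distribution is possible for multivariate signals. \emph{Annals of Statistics} 50, 303--323.
\item Graf, S., and H. Luschgy (2000). \emph{Foundations of Quantization for Probability Distributions}. Springer.
\item Higgins, A. (2021). Fixed $T$ estimation of linear panel data models with interactive fixed effects. arXiv:2110.05579.
\item Holtz-Eakin, D., W. Newey, and H. S. Rosen (1988). Estimating vector autoregressions with panel data. \emph{Econometrica} 56, 1371--1395.
\item Hu, Y., and S. M. Schennach (2008). Instrumental variable treatment of nonclassical measurement error models. \emph{Econometrica} 76, 195--216.
\item Moon, H. R., and M. Weidner (2015). Linear regression for panel with unknown number of factors as interactive fixed effects. \emph{Econometrica} 83, 1543--1579.
\item Phillips, R. F., and B. D. Williams (2024). A simple interactive fixed effects estimator for short panels. arXiv:2410.12709.
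\item R\'enyi, A. (1959). On the dimension and entropy of probability distributions. \emph{Acta Mathematica Academiae Scientiarum Hungaricae} 10, 193--215.
\item Schoenberg, I. J. (1946). Contributions to the problem of approximation of equidistant data by analytic functions, Part A. \emph{Quarterly of Applied Mathematics} 4, 45--99.
\item Tao, T. (2010). Sumset and inverse sumset theory for Shannon entropy. \emph{Combinatorics, Probability and Computing} 19, 603--639.
\item Wu, Y., and P. Yang (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. \emph{Annals of Statistics} 48, 1981--2007.
\item Xu, G., H. Liu, L. Tong, and T. Kailath (1995). A least-squares approach to blind channel identification. \emph{IEEE Transactions on Signal Processing} 43, 2982--2993.
\item Zeleneev, A. (2020). Identification and estimation of network models with nonparametric unobserved heterogeneity. Working paper.
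\end{list}

\end{document}
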